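\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{algorithm}[theorem]{Algorithm}
\def\R{\mathbb R}\def\N{\mathbb N}\def\SS{\mathbb S}\def\T{\mathbb T}\def\P{\mathbb P}
\def\AA{\mathcal A}\def\DD{\mathcal D}\def\KK{\mathcal K}\def\MM{\mathcal M}
\def\OO{\mathcal O}\def\PP{\mathcal P}\def\TT{\mathcal T}\def\UU{\mathcal U}
\def\XX{\mathcal X}\def\ZZ{\mathcal Z}\def\eps{\varepsilon}
\def\enorm#1{|\!|\!|#1|\!|\!|}
\def\osc{{\rm osc}}\def\err{{\rm err}}\def\cost{{\rm cost}}\def\size{{\rm size}}
\def\div{{\rm div}\,}\def\refine{{\tt refine}}
\def\step#1{\smallskip\noindent{\bf Step~#1.}\ }

\title{Adaptive finite elements\\ with instance-optimal computational costs}
\author{Claude}
\date{Autonomous unpublished manuscript}
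\subjclass[2020]{65N30, 65N50, 65N55, 65Y20, 41A17}

\begin{document}

\begin{abstract}
Let $N(\eps)$ be the least number of elements of a shape-regular triangulation on which the solution of a second-order elliptic PDE can be approximated with total error at most $\eps$. We construct an adaptive algorithm that reaches total error $\eps$ with $\OO(N(\eps))$ operations, all work included. The constant is independent of the load and of the tolerance. No approximation class is involved and no logarithm is lost. The result holds in every dimension $d\ge2$, for coefficients that are piecewise constant on the initial mesh. It covers linear problems with elements of any degree, and strongly monotone nonlinear problems, with or without an energy, with lowest-order elements. The standard adaptive loop does not have this property: on some loads, its costs are at least of order $N(\eps)^2$.
\end{abstract}

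\maketitle

\section{Introduction}

\subsection{State of the art}

Suppose that at least $N(\eps)$ elements are needed to approximate the solution of an elliptic PDE with accuracy $\eps$. Then every finite element method spends at least $N(\eps)$ operations, because it has to write down a mesh. Gantner, Haberl, Praetorius, and Schimanko~\cite{ghps} state the aim of attaining the least possible costs up to a constant factor. The theory of adaptive FEM has approached this aim from two sides.

The first line of work concerns algebraic rates. If $N(\eps)\le C\eps^{-1/s}$, then standard adaptive FEM generates meshes with $\OO(\eps^{-1/s})$ elements~\cite{stevenson07,ckns,axioms}. See~\cite{ds} for arbitrary D\"orfler parameters below one and~\cite{li} for maximum marking. The same bound holds for the cumulative costs. This is shown in~\cite{stevenson07} for a sufficiently accurate solver and in~\cite{ghps,bfmps} for contractive solvers steered by the error estimator. These results compare the algorithm with a power law that majorizes $N(\cdot)$. For a given load and a given tolerance, every such power law can lie far above $N(\eps)$.

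The second line concerns instance optimality, where the algorithm is compared with the best mesh for the problem at hand. It starts with the coarsening algorithm of Binev, Dahmen, and DeVore~\cite{bdd}. Diening, Kreuzer, and Stevenson~\cite{dks} obtain instance optimality without coarsening, for the two-dimensional Poisson problem and a modified maximum strategy; see~\cite{ks,ip} for extensions. These instance-wise bounds concern the size of the mesh and not the work needed to find it.

To our knowledge, no algorithm is known whose costs are $\OO(N(\eps))$ for all loads and tolerances. We give one. It cannot be obtained by combining the two lines of work, since the standard loop fails for every choice of marking and solver (Proposition~\ref{prop:lower}).

\subsection{Model problem}

On a bounded polyhedral Lipschitz domain $\Omega\subset\R^d$ with $d\ge2$, and for $f\in L^2(\Omega)$, we solve
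\begin{equation}\label{eq:pde}
 -\div A(\nabla u^\star)=f\quad\text{in }\Omega,\qquad u^\star=0\quad\text{on }\partial\Omega.
\end{equation}
The flux $A$ is strongly monotone and Lipschitz continuous, and it may differ between the elements of an initial mesh $\TT_0$. We use Lagrange elements of fixed degree $p$, where $p=1$ if $A$ is nonlinear. Accuracy is measured by the total error, i.e., energy error plus data oscillation. The minimum defining $N(\eps)$ runs over \emph{all} shape-regular conforming triangulations that resolve $\TT_0$, and not only over those generated by bisection.

\subsection{Adaptive algorithm}

The algorithm first refines the mesh until the data are resolved. It then halves an error bound $\delta$ until $\delta\le\eps$, by repeating
\[
 \boxed{\text{ Select active functions \& Relax }}\quad\longrightarrow\quad\boxed{\text{ Thin out }}
\]
The iterate is a short linear combination of nodal basis functions from different levels. A relaxation is a Zarantonello step restricted to a set of active functions. The mesh is refined whenever a new function is needed, and it is never coarsened. The active functions need not form a tree, so one step may visit only a small part of the mesh.

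\subsection{Main results}

Theorems~\ref{thm:conv} and~\ref{thm:cost} show that the algorithm returns a conforming bisection mesh $\TT_\eps$ and a finite element function $u_\eps$ with
\begin{equation}\label{eq:main}
 \err(\TT_\eps,u_\eps)\le\eps\qquad\text{and}\qquad N(\eps)\le\#\TT_\eps\le\cost(\eps)\le C_{\rm opt}\,N(\eps),
\end{equation}
where $C_{\rm opt}$ is independent of $f$ and $\eps$. We comment on this result and its proof.

$\bullet$ The tolerance is the same on both sides of~\eqref{eq:main}. Up to a constant, finding the mesh and solving the PDE thus costs no more than writing down the best mesh. In particular, every rate that is possible, algebraic or not, is attained with respect to the costs.

$\bullet$ The obstacle is that $N(\delta)$ can stay almost constant while $\delta$ decreases by many orders of magnitude. Theorem~\ref{thm:sparse} shows that the number of significant multilevel coefficients cannot behave in this way: at accuracy $\delta\gg\eps$, only $\OO(1+N(\eps)(\eps/\delta)^{1/\sigma})$ of them matter, with $\sigma=2p-1/2$. This is a Bernstein inequality. The known inverse estimates for adaptive meshes, e.g.~\cite{bddp}, bound a Besov norm by a power of $N$ times the norm of the function. Here the PDE allows us to replace that norm by the \emph{error}.

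$\bullet$ To profit from this, the residual has to be localized and evaluated on sets without tree structure. This is done in Proposition~\ref{prop:loc} and Lemma~\ref{lem:impl}. The optimal wavelet methods for nonlinear problems in~\cite{cdd03,rs} rely on trees.

$\bullet$ Several tools are borrowed. Alternating inexact iteration and thresholding is due to Cohen, Dahmen, and DeVore~\cite{cdd02}; see~\cite{stevenson03} for frames and~\cite{beev} for multilevel nodal frames. Relaxation on multilevel active sets goes back to R\"ude~\cite{ruede}. Comparing residuals with discrete functionals is in the spirit of~\cite{kv}. Telescoping local polynomial approximations in $L^\tau$ with $\tau<1$ follows~\cite{dp}. Compressed trees are standard in computational geometry~\cite{hp}, and related ring partitions appear in~\cite{cdpx}.

\subsection{Outline}

Section~\ref{sec:main} contains the setting, the algorithm, and the precise statements. Section~\ref{sec:loc} proves the localization of the residual, Section~\ref{sec:conv} convergence, and Section~\ref{sec:sparse} the Bernstein inequality. The costs are estimated in Section~\ref{sec:cost}. Section~\ref{sec:lower} proves the lower bound for the standard loop.

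\section{Main results}\label{sec:main}

\subsection{Assumptions on the model problem}

Let $\TT_0$ be a conforming triangulation of $\Omega$ into compact simplices and let $p\in\N$. We suppose that $A:\Omega\times\R^d\to\R^d$ has the following properties, with $0<\alpha\le L$:
\begin{itemize}
\item[\bf(P1)] $A(x,\cdot)$ depends only on the element of $\TT_0$ containing $x$, and $A(x,0)=0$.
\item[\bf(P2)] $(A(x,\xi)-A(x,\xi'))\cdot(\xi-\xi')\ge\alpha|\xi-\xi'|^2$ and $|A(x,\xi)-A(x,\xi')|\le L|\xi-\xi'|$.
\item[\bf(P3)] If $p\ge2$, then $A(x,\cdot)$ is linear. It need not be symmetric.
\end{itemize}
Let $(\cdot,\cdot)$ and $\|\cdot\|$ be the scalar product and the norm of $L^2(\Omega)$. Define $(\AA v)(w):=(A(\nabla v),\nabla w)$ and $F(w):=(f,w)$. Then $\AA u^\star=F$ has a unique solution $u^\star\in H^1_0(\Omega)$~\cite[Section~25.4]{zeidler}.

We write $\P_k$ for the polynomials of degree at most $k$, with $\P_{-1}:=\{0\}$, and $\|\cdot\|_r$ for the (quasi-)norm of $\ell^r$. Unless stated otherwise, the constants hidden in $\lesssim$ and $\simeq$ depend only on $\TT_0$, $p$, $\alpha$, $L$, and, where comparison meshes occur, on the constant $\kappa$ below.

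\subsection{Mesh-refinement}

We use Maubach bisection with the initialization of~\cite{dgs}, which applies to any $\TT_0$. Let $\refine(\TT,\MM)$ be the coarsest conforming refinement of $\TT$ in which all elements of $\MM\subseteq\TT$ are bisected. Let $\T$ be the set of meshes obtained from $\TT_0$ in this way. The following is proved in~\cite{dgs}:
\begin{itemize}
\item[\bf(R1)] The meshes in $\T$ are uniformly shape regular.
\item[\bf(R2)] The mesh $\TT^j$ obtained from $\TT_0$ by $jd$ generations of bisections is conforming.
\item[\bf(R3)] If $\TT_{\ell+1}=\refine(\TT_\ell,\MM_\ell)$ for all $\ell$, then $\#\TT_\ell-\#\TT_0\lesssim\sum_{\ell'<\ell}\#\MM_{\ell'}$.
\end{itemize}
We call $K\in\TT^j$ a \emph{cell} of \emph{level} $j$. It has diameter $\simeq2^{-j}$ and $2^d$ \emph{children} in $\TT^{j+1}$. Its patch $\omega_K$ is the union of the cells of level $j$ that touch $K$. If $K'\subseteq K$ are cells, then $\omega_{K'}\subseteq\omega_K$. A sum over $K$ without further specification runs over the cells of all levels.

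\subsection{Comparison meshes and total error}

Let $\SS$ be the set of all conforming triangulations $\TT$ of $\Omega$ such that each $T\in\TT$ lies in an element of $\TT_0$ and $h_T:={\rm diam}(T)$ satisfies $h_T^d\le\kappa|T|$. Here $\kappa$ is any constant for which $\T\subseteq\SS$. Let $\omega_T$ be the union of the elements of $\TT$ that touch $T$. Since $\Omega$ is Lipschitz, the elements containing a given point are connected through faces containing that point. Hence touching elements have comparable diameters, and the patches have bounded overlap.

Let $\XX(\TT)\subset H^1_0(\Omega)$ be the space of continuous $\TT$-piecewise polynomials of degree $p$. Let $\PP$ be the space of $\TT_0$-piecewise polynomials of degree $p-2$, so that $\PP=\{0\}$ for $p=1$. For $v\in\XX(\TT)$, define
\begin{equation}\label{eq:err}
 \err(\TT,v):=\|\nabla(u^\star-v)\|+\osc(\TT),\qquad
 \osc(\TT)^2:=\sum_{T\in\TT}h_T^2\min_{g\in\PP}\|f-g\|_{L^2(\omega_T)}^2 .
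\end{equation}
Section~\ref{sec:remarks} relates this to other notions of total error. The benchmark is
\[
 N(\eps):=\min\big\{\#\TT:\ \TT\in\SS\text{ and }\err(\TT,v)\le\eps\text{ for some }v\in\XX(\TT)\big\}.
\]
It is finite, since uniform refinement drives the total error to zero.

\subsection{Multilevel functions and iterative solver}\label{sec:frame}

Let $\XX^j:=\XX(\TT^j)$. These spaces are nested and their meshes are quasi-uniform of size $2^{-j}$. Hence the classical multilevel estimates~\cite{by,oswald}
\begin{equation}\label{eq:bpx}
 \Big\|\nabla\sum_{j\ge0}v_j\Big\|^2\lesssim\sum_{j\ge0}4^j\|v_j\|^2,\qquad
 \sum_{j\ge0}4^j\min_{w_j\in\XX^j}\|w-w_j\|^2\lesssim\|\nabla w\|^2
\end{equation}
hold for all $v_j\in\XX^j$ and $w\in H^1_0(\Omega)$.

Let $\Lambda_j$ be the set of pairs $\mu=(j,z)$, where $z\in\Omega$ is a Lagrange node of $\TT^j$, and let $\Lambda:=\bigcup_j\Lambda_j$. Let $\varphi_\mu\in\XX^j$ be the nodal basis function times $c_\Phi2^{j(d/2-1)}$, so that $\|\nabla\varphi_\mu\|\simeq1$. By~\eqref{eq:bpx}, we can fix $c_\Phi\simeq1$ such that $\Phi c:=\sum_\mu c_\mu\varphi_\mu$ satisfies $\|\nabla\Phi c\|\le\|c\|_2$.

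For $(j,z)\in\Lambda_j$, fix a cell $K_z\in\TT^j$ containing $z$, say the one with the lexicographically first barycenter. Define $Q_jw\in\XX^j$ by $(Q_jw)(z):=(\Pi_{K_z}w)(z)$, where $\Pi_K$ is the $L^2(K)$-orthogonal projection onto $\P_p$. Then $Q_j$ is an $L^2$-stable projection onto $\XX^j$. With $Q_{-1}:=0$, define $a(w)=(a_\mu(w))_{\mu\in\Lambda}$ by
\[
 (Q_j-Q_{j-1})w=\sum_{\mu\in\Lambda_j}a_\mu(w)\varphi_\mu .
\]
Then~\eqref{eq:bpx} gives
\begin{equation}\label{eq:frame}
 \Phi a(w)=w\quad\text{and}\quad\|a(w)\|_2\lesssim\|\nabla w\|\qquad\text{for all }w\in H^1_0(\Omega).
\end{equation}
Therefore $\enorm w:=\min\{\|c\|_2:\Phi c=w\}$ is a Hilbert norm with $\|\nabla w\|\le\enorm w\lesssim\|\nabla w\|$. For $R\in H^{-1}(\Omega)$, let $\Phi^*R:=(R(\varphi_\mu))_{\mu\in\Lambda}$. With respect to $\enorm\cdot$, the dual norm of $R$ is $\|\Phi^*R\|_2$ and its Riesz representative is $\Phi\Phi^*R$.

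Let $\widetilde\alpha$ and $\widetilde L$ be monotonicity and Lipschitz constants of $\AA$ in this norm, and let $\nu:=\widetilde\alpha/\widetilde L^2$. Expanding the square shows that the Zarantonello iteration contracts:
\begin{equation}\label{eq:zar}
 \enorm{u^\star-v-\nu\,\Phi\Phi^*(F-\AA v)}\le q_0\,\enorm{u^\star-v},\qquad q_0:=(1-\widetilde\alpha^2/\widetilde L^2)^{1/2}<1 .
\end{equation}

\subsection{Local indicators}

Let $W_j$ be the space of functionals
\[
 \rho(w)=\sum_{K\in\TT^j}\int_K\rho_Kw+\sum_E\int_E\rho_Ew
 \qquad\text{with }\rho_K\in\P_{p-2},\ \rho_E\in\P_{p-1},
\]
where $E$ runs over the interior faces of $\TT^j$. For $K\in\TT^j$, $R\in H^{-1}(\Omega)$, and $m\in\N$, let
\[
 \|R\|_{K,m}:=\sup\big\{R(w):\ w\in\XX^{j+m},\ w=0\text{ outside }\omega_K,\ \|\nabla w\|\le1\big\}.
\]
With the integers $m$ and $i$ from Proposition~\ref{prop:loc} below, define
\[
 \beta_K(R):=\min_{\rho\in W_j}\|R-\rho\|_{K,m+i},\qquad
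 o_K:=2^{-j}\min_{g\in\PP}\|f-g\|_{L^2(\omega_K)} .
\]
Both are least-squares problems of bounded size, and $\beta_K$ is a seminorm.

Let $\KK_0$ be the set of cells of level less than $i$, and let $J\in\N$. For a set $\KK$ of cells, let $\Lambda(\KK)$ consist of all $(j,z)\in\Lambda$ such that $z$ lies in a cell of level $j$ that belongs to $\KK$ or descends from a cell of $\KK$ by at most $Ji$ levels. The next result says that a residual is concentrated near the cells on which it is far from a discrete functional.

\begin{proposition}\label{prop:loc}
There exist $m,i\in\N$ and $C_{\rm loc}>0$, depending only on $\TT_0$ and $p$, such that all $R\in H^{-1}(\Omega)$, all $\KK\supseteq\KK_0$, and all $J\in\N$ satisfy
\[
 \Big(\sum_{\mu\notin\Lambda(\KK)}R(\varphi_\mu)^2\Big)^{1/2}
 \le C_{\rm loc}\Big[2^{-J/2}\|\Phi^*R\|_2+\Big(\sum_{K\notin\KK}\beta_K(R)^2\Big)^{1/2}\Big].
\]
\end{proposition}

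Throughout, let
\[
 \tau:=1/(2p)\qquad\text{and}\qquad\sigma:=1/\tau-1/2 .
\]
For a finitely supported $c=(c_\mu)_{\mu\in\Lambda}$, let $|c|_\tau$ be the $\ell^\tau$-quasi-norm of its entries of level at least one. For $K\in\TT^j$, let
\[
 b_K(c):=\sum_{\mu=(j,z),\ z\in K}|c_\mu|,\qquad
 U_K(c):=\sum_{K'\subsetneq K}\Big(\frac{|K'|}{|K|}\Big)^{1/2}b_{K'}(c).
\]
Given $\vartheta,\delta>0$, define
\begin{equation}\label{eq:U}
 \UU(c,\delta):=\{K:\ U_K(c)>t\},\qquad\text{where}\quad t^{2-\tau}\,|c|_\tau^\tau=(\vartheta\delta)^2,
\end{equation}
and $\UU(c,\delta):=\emptyset$ if $|c|_\tau=0$. Let $\UU^+(c,\delta)$ be the set of cells that touch a cell of $\UU(c,\delta)$ of the same level.

\subsection{Adaptive algorithm}

The algorithm keeps a \emph{current mesh} in $\T$, initially $\TT_0$, together with the forest of all simplices generated so far. Whenever it needs a cell that has not been generated, it refines the current mesh until this cell appears in the forest.

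\begin{algorithm}\label{alg}
{\bf Input:} Load $f$, tolerance $\eps>0$, parameters $J,M\in\N$ and $0<\vartheta<1$.
\begin{itemize}
\item[\rm(i)] For $B=1,2,4,\dots$, start from $\DD:=\TT_0$ and recursively add the children of each $K\in\DD$ with $o_K>\vartheta\eps/\sqrt B$. Abandon the attempt as soon as $\#\DD>B$. Keep the first completed set $\DD$ and compute $\beta_K(F)$ for all $K\in\DD$.
\item[\rm(ii)] Let $v_0:=0$ if $p=1$, and let $v_0$ be the Galerkin solution in $\XX^0$ otherwise. Let $c$ be its coefficient vector on level zero. Compute $\zeta^2:=\sum_{\mu\in\Lambda(\DD\cup\KK_0)}(F-\AA v_0)(\varphi_\mu)^2$ and the least $k_0\in\N_0$ with $2^{k_0}\eps\ge\eps+2\zeta/\widetilde\alpha$.
\item[\rm(iii)] For $\delta=\eps,2\eps,\dots,2^{k_0}\eps$, let $\DD_\delta\subseteq\DD$ consist of the cells with the largest $\beta_K(F)$, as few as possible, such that $\sum_{K\in\DD\setminus\DD_\delta}\beta_K(F)^2\le(\vartheta\delta)^2$.
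\item[\rm(iv)] For $\delta=2^{k_0}\eps,\dots,2\eps,\eps$, perform \emph{stage $\delta$}, i.e., $M$ times {\rm(a)} and then once {\rm(b)}:
\begin{itemize}
\item[\rm(a)] {\bf Relax.} With $v:=\Phi c$ and $\KK:=\UU^+(c,\delta)\cup\DD_\delta\cup\KK_0$, add $\nu\,(F-\AA v)(\varphi_\mu)$ to $c_\mu$ for all $\mu\in\Lambda(\KK)$.
\item[\rm(b)] {\bf Thin.} For $\mu=(j,z)$, let $\widetilde a_\mu:=a_\mu(\Phi c)$ if $j=0$ or if $z$ lies in a cell of $\UU^+(c,\delta)$ of level $j-1$, and let $\widetilde a_\mu:=0$ otherwise. Delete from $\widetilde a$ as many entries of level at least one as possible, such that the deleted part has $\ell^2$-norm at most $3\delta/8$. Replace $c$ by the result.
\end{itemize}
\end{itemize}
{\bf Output:} The current mesh $\TT_\eps$ and $u_\eps:=\Phi c$, written in the nodal basis of $\XX(\TT_\eps)$.
\end{algorithm}

We count operations in exact real arithmetic. Unit costs are charged for an arithmetic operation, a comparison, a power with fixed exponent, a pointer operation, and an evaluation of $A$. The same holds for each of the integrals $\int_Tf^2$ and $\int_Tfq$ over a generated simplex $T$, where $q\in\P_p$. Such access to the data is also needed to evaluate the usual residual estimator. Let $\cost(\eps)$ be the total number of operations of Algorithm~\ref{alg}, including mesh-refinement and all bookkeeping.

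\subsection{Statement of the main results}

The first theorem fixes the parameters and shows that the tolerance is met.

\begin{theorem}\label{thm:conv}
Suppose {\rm(P1)--(P3)}. There exist $J$, $M$, and $\vartheta$, depending only on $\TT_0$, $p$, $\alpha$, and $L$, such that Algorithm~\ref{alg} terminates for all $f\in L^2(\Omega)$ and $\eps>0$. Stage $\delta$ starts with $\enorm{u^\star-\Phi c}\le\delta$ and ends with $\enorm{u^\star-\Phi c}\le\delta/2$. The output satisfies $u_\eps\in\XX(\TT_\eps)$ and $\err(\TT_\eps,u_\eps)\le\eps$.
\end{theorem}

The second theorem is the Bernstein inequality. It does not refer to the algorithm.

\begin{theorem}\label{thm:sparse}
Suppose {\rm(P1)--(P3)}. Let $\TT\in\SS$ and $v\in\XX(\TT)$. Then each of the sequences $(a_\mu(u^\star))_{\mu\notin\Lambda_0}$ and $(\beta_K(F))_K$ can be written as $x'+x''$ with
\[
 \|x'\|_\tau\lesssim(\#\TT)^\sigma\,\err(\TT,v)\qquad\text{and}\qquad\|x''\|_2\lesssim\err(\TT,v).
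\]
\end{theorem}

Our main result is the following. The choice $C_{\rm tol}=1$ gives~\eqref{eq:main}.

\begin{theorem}\label{thm:cost}
Suppose {\rm(P1)--(P3)}, choose the parameters as in Theorem~\ref{thm:conv}, and let $C_{\rm tol}\ge1$. Then Algorithm~\ref{alg} can be implemented such that
\[
 \#\TT_\eps\le\cost(\eps)\le C_{\rm opt}\,N(C_{\rm tol}\,\eps)\qquad\text{for all }f\in L^2(\Omega)\text{ and all }\eps>0 .
\]
The constant $C_{\rm opt}$ depends only on $\TT_0$, $p$, $\alpha$, $L$, $\kappa$, and $C_{\rm tol}$.
\end{theorem}

\begin{corollary}\label{cor}
Let $N_\T(\eps)$ be defined as $N(\eps)$, but with $\T$ in place of $\SS$. Then $N(\eps)\le N_\T(\eps)\lesssim N(2\eps)\le N(\eps)$, uniformly in $f$ and $\eps$.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:conv} gives $N_\T(\eps)\le\#\TT_\eps$. Apply Theorem~\ref{thm:cost} with $C_{\rm tol}=2$.
\end{proof}

Finally, the standard loop cannot satisfy Theorem~\ref{thm:cost}. The following bound applies in particular to the algorithm of~\cite{ghps}, for all parameters and all solvers.

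\begin{proposition}\label{prop:lower}
Let $A(x,\xi)=\xi$. For each $n\in\N$, there is a load $f\in L^2(\Omega)$ with $N(1/2)\lesssim n$ and the following property. If $\TT_{\ell+1}=\refine(\TT_\ell,\MM_\ell)$ with arbitrary $\MM_\ell\ne\emptyset$ for all $\ell$, and if $\|\nabla(u^\star-v)\|\le1/2$ for some $\ell$ and $v\in\XX(\TT_\ell)$, then $\sum_{\ell'\le\ell}\#\TT_{\ell'}\ge n^2/2$.
\end{proposition}

\subsection{Remarks on the setting}\label{sec:remarks}

{\bf Total error.} By Corollary~\ref{cor}, replacing $\err$ by an equivalent quantity only changes constants. For $p=1$, we have $\osc(\TT)^2\simeq\sum_Th_T^2\|f\|^2_{L^2(T)}$. By efficiency of the residual estimator~\cite{verfuerth}, $\err$ is then equivalent to the quasi-error of~\cite{ghps} and to the total error of~\cite{dks}.

For any $p$, the degree $p-2$ in~\eqref{eq:err} may be replaced by any fixed higher degree. Indeed, if $g$ is a polynomial of that degree, then $h_T\|g+\div A(\nabla v)\|_{L^2(T)}\lesssim\|\nabla(u^\star-v)\|_{L^2(T)}+h_T\|f-g\|_{L^2(T)}$, where $\div A(\nabla v)|_T\in\P_{p-2}$, and norms of polynomials on $T$ and on neighboring patches are equivalent. In particular, $\err$ is equivalent to the energy error alone if $f$ is a $\TT_0$-piecewise polynomial of fixed degree.

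{\bf Limitations.} For $p\ge2$, the proof needs the oscillation on patches, and we make no claim for the smaller elementwise oscillation. We do not treat coefficients that vary inside the initial elements, which are allowed in~\cite{ghps}. The parameters depend on $\TT_0$, $p$, $\alpha$, and $L$ through constants that we do not compute. We do not analyze rounding errors and report no numerical experiments.

\section{Proof of Proposition~\ref{prop:loc} (localization of the residual)}\label{sec:loc}

We proceed in four steps.

\step1 For each $m\in\N$, we claim that
\begin{equation}\label{eq:bessel}
 \sum_K\|R\|_{K,m}^2\lesssim4^m\|\Phi^*R\|_2^2 .
\end{equation}
For finitely many cells $K$, choose test functions $w_K$ with $\|\nabla w_K\|=\|R\|_{K,m}$ and $R(w_K)=\|R\|_{K,m}^2$. For $K\in\TT^j$, the Friedrichs inequality gives $\|w_K\|\lesssim2^{-j}\|\nabla w_K\|$. Patches of equal level have bounded overlap, so~\eqref{eq:bpx} shows that $w:=\sum_Kw_K$ satisfies $\|\nabla w\|^2\lesssim4^m\sum_K\|R\|^2_{K,m}$. Since $\sum_K\|R\|_{K,m}^2=R(w)\lesssim\|\Phi^*R\|_2\|\nabla w\|$, the claim follows.

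\step2 We choose $m$. For $\rho\in W_j$ and $K\in\TT^j$, let
\[
 \eta_K(\rho)^2:=4^{-j}\sum_{K'}\|\rho_{K'}\|_{L^2(K')}^2+2^{-j}\sum_E\|\rho_E\|_{L^2(E)}^2,
\]
where the sums run over the cells of level $j$ in $\omega_K$ and the faces shared by two of them. The Friedrichs and trace inequalities give $|\rho(w)|\lesssim\eta_K(\rho)\|\nabla w\|$ for all $w\in H^1_0(\Omega)$ that vanish outside $\omega_K$.

Conversely, the bubble function technique~\cite{verfuerth} provides such a function $w$ that is a $\TT^j$-piecewise polynomial of degree $p+d$, with $\|\nabla w\|=1$ and $\rho(w)\gtrsim\eta_K(\rho)$. Its Lagrange interpolant $Iw\in\XX^{j+m}$ vanishes outside $\omega_K$, and an inverse estimate gives $\|\nabla(w-Iw)\|\lesssim2^{-m}$. Hence we can fix $m$ so large that $\rho(Iw)\gtrsim\eta_K(\rho)$. With $\|\cdot\|_K:=\|\cdot\|_{K,m}$, this proves
\begin{equation}\label{eq:eff}
 \|\rho\|_K\simeq\eta_K(\rho)\qquad\text{for all }\rho\in W_j\text{ and }K\in\TT^j .
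\end{equation}

\step3 We choose $i$. Let $K\in\TT^j$, and let $K'$ run over the $2^{id}$ descendants of $K$ of level $j+i$. Each $\rho\in W_j$ belongs to $W_{j+i}$, with the same densities on cells and old faces and with density zero on new faces. By~\eqref{eq:eff} and the bounded overlap of the patches $\omega_{K'}\subseteq\omega_K$,
\[
 \sum_{K'}\|\rho\|_{K'}^2\lesssim\sum_{K'}\eta_{K'}(\rho)^2\lesssim2^{-i}\eta_K(\rho)^2\le C\,2^{-i}\|\rho\|_K^2,
\]
where $C$ is independent of $i$. Let $\rho$ attain the minimum in $\beta_K(R)$. The test functions for $\|\cdot\|_K$ and $\|\cdot\|_{K'}$ are admissible for $\|\cdot\|_{K,m+i}$. Hence $\|R-\rho\|_K$ and $\|R-\rho\|_{K'}$ are at most $\beta_K(R)$. For sufficiently large $i$, which we now fix, the triangle inequality yields
\begin{equation}\label{eq:rec}
 \sum_{K'}\|R\|_{K'}^2\le\tfrac12\|R\|_K^2+C'\beta_K(R)^2 .
\end{equation}

\step4 Let $\mathcal G_0:=\KK$. Let $\mathcal G_{l+1}$ consist of the cells outside $\KK$ whose ancestor $i$ levels higher lies in $\mathcal G_l$. Since $\KK_0\subseteq\KK$, these sets form a partition of all cells. Let $X_l$ and $Y_l$ be the sums of $\|R\|_K^2$ and of $\beta_K(R)^2$ over $\mathcal G_l$. Then $X_1\lesssim\|\Phi^*R\|_2^2$ by~\eqref{eq:bessel}, and $X_{l+1}\le\frac12X_l+C'Y_l$ by~\eqref{eq:rec}. The geometric series gives
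\[
 \sum_{l>J}X_l\lesssim2^{-J}\|\Phi^*R\|_2^2+\sum_{l\ge1}Y_l .
\]
If $\mu=(j,z)\notin\Lambda(\KK)$, then any $K\in\TT^j$ containing $z$ lies in some $\mathcal G_l$ with $l>J$, and $|R(\varphi_\mu)|\lesssim\|R\|_K$. Each cell contains boundedly many nodes of its level, so the proof is complete.\qed

\section{Proof of Theorem~\ref{thm:conv} (convergence)}\label{sec:conv}

In this section, hidden constants are independent of $J$, $M$, and $\vartheta$, unless stated otherwise. The local deviation of $v\in H^1_0(\Omega)$ from a polynomial is measured by
\[
 \gamma_K(v):=|K|^{-1/2}\min_{q\in\P_p}\|\nabla(v-q)\|_{L^1(K)} .
\]

\begin{lemma}\label{lem:local}
Let $v\in H^1_0(\Omega)$, $K\in\TT^j$, and $\mu=(j+1,z)\in\Lambda$ with $z\in K$. Then $\beta_K(\AA v)$ and $|a_\mu(v)|$ are both bounded by a constant times
\begin{equation}\label{eq:local}
 \sum_{K'\in\TT^j,\ K'\subseteq\omega_K}\gamma_{K'}(v).
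\end{equation}
For finitely supported $c$, it holds that $\gamma_K(\Phi c)\lesssim U_K(c)$ and
\begin{equation}\label{eq:Ubounds}
 \sum_KU_K(c)^\tau\lesssim|c|_\tau^\tau,\qquad
 \#\UU(c,\delta)\lesssim\Big(\frac{|c|_\tau}{\vartheta\delta}\Big)^{1/\sigma},\qquad
 \sum_{K\notin\UU(c,\delta)}U_K(c)^2\lesssim(\vartheta\delta)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $h:=2^{-j}$. For $K'\in\TT^j$, let $q_{K'}$ be a minimizer in $\gamma_{K'}(v)$ with $\int_{K'}(v-q_{K'})=0$. Let $G$ be the sum of $\|\nabla(v-q_{K'})\|_{L^1(K')}$ over $K'\subseteq\omega_K$, so that~\eqref{eq:local} is equivalent to $h^{-d/2}G$.

\step1 By (P1) and (P3), the field $A(\nabla q_{K'})$ is a polynomial of degree $p-1$ on $K'$. Integration by parts shows that $\rho(w):=\sum_{K'\in\TT^j}\int_{K'}A(\nabla q_{K'})\cdot\nabla w$ belongs to $W_j$. The test functions for $\beta_K$ satisfy $\|\nabla w\|_{L^\infty}\lesssim h^{-d/2}$. Hence (P2) gives $\beta_K(\AA v)\lesssim h^{-d/2}G$.

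\step2 We glue the polynomials as in~\cite{veeser}. For $K'\subseteq\omega_K$, the Poincar\'e and trace inequalities give
\[
 \|v-q_{K'}\|_{L^1(K')}+h\|v-q_{K'}\|_{L^1(\partial K')}\lesssim hG .
\]
By equivalence of norms on $\P_p$, each of the following is pointwise $\OO(h^{1-d}G)$:
\begin{itemize}
\item $\Pi_{K''}v-q_{K'}$ on $K''$, where $K''$ is $K'$ or one of its children;
\item the difference of the two polynomials on a face shared by cells in $\omega_K$;
\item $q_{K'}$ on a face of $K'$ that lies in $\partial\Omega$.
\end{itemize}
The cells containing a point $y\in K$ lie in $\omega_K$ and are connected through faces containing $y$. If $y\in\partial\Omega$, one of them has a boundary face containing $y$. Hence $(Q_jv-q_K)(y)=\OO(h^{1-d}G)$ at all Lagrange nodes $y$ of $K$, and thus on all of $K$. Likewise, $(Q_{j+1}v-q_K)(z)=\OO(h^{1-d}G)$. The scaling of $\varphi_\mu$ gives $|a_\mu(v)|\lesssim h^{d/2-1}h^{1-d}G=h^{-d/2}G$.

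\step3 The terms of $\Phi c$ of level at most $j$ are polynomial on $K$. Moreover, $\|\nabla\varphi_\mu\|_{L^1(K')}\lesssim|K'|^{1/2}$ on each cell $K'$ of the level of $\mu$. This proves $\gamma_K(\Phi c)\lesssim U_K(c)$. Since $\tau\le1$ and each cell has one ancestor on each coarser level,
\[
 \sum_KU_K(c)^\tau\le\sum_{K'\notin\TT_0}b_{K'}(c)^\tau\sum_{l\ge1}2^{-ld\tau/2}\lesssim|c|_\tau^\tau .
\]
With $t$ from~\eqref{eq:U}, the other two quantities in~\eqref{eq:Ubounds} are therefore $\lesssim t^{-\tau}|c|_\tau^\tau$ and $\lesssim t^{2-\tau}|c|_\tau^\tau$, respectively. It remains to insert $t$ and to use $1/\sigma=2\tau/(2-\tau)$.
\end{proof}

\begin{lemma}\label{lem:data}
Let $C_{\rm tol}\ge1$. Algorithm~\ref{alg}{\rm(i)} terminates with $\#\DD\le B\lesssim N(C_{\rm tol}\eps)$, where the constant also depends on $\vartheta$ and $C_{\rm tol}$. Moreover,
\begin{equation}\label{eq:data}
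 \sum_{K\notin\DD}\beta_K(F)^2\lesssim(\vartheta\eps)^2\qquad\text{and}\qquad\osc(\TT_\eps)\lesssim\vartheta\eps .
\end{equation}
\end{lemma}

\begin{proof}
\step1 Let $\TT\in\SS$ have $N:=N(C_{\rm tol}\eps)$ elements and $\osc(\TT)\le C_{\rm tol}\eps$. For $\lambda\ge1$, call $K\in\TT^j$ \emph{large} if all $T\in\TT$ that meet $K$ satisfy $h_T<\lambda2^{-j}$. The number of large cells is
\[
 \sum_{K\text{ large}}\ \sum_{T\in\TT}\frac{|T\cap K|}{|K|}\lesssim\sum_{T\in\TT}\ \sum_{j:\,2^jh_T<\lambda}2^{jd}|T|\lesssim\lambda^dN .
\]
Any other cell $K\in\TT^j$ meets some $T$ with $h_T\ge\lambda2^{-j}$. The sum of the hat functions of the vertices of $T$ equals one on $T$, vanishes outside $\omega_T$, and has gradient $\lesssim h_T^{-1}$. Each point of $\omega_K$ is joined to $T$ by a path in $\overline\Omega$ of length $\lesssim2^{-j}$. Hence $\omega_K\subseteq\omega_T$ if $\lambda$ is large enough, and then
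\[
 \sum_{K\text{ not large}}o_K^2\lesssim\sum_{T\in\TT}\ \sum_{j:\,2^jh_T\ge\lambda}4^{-j}\min_{g\in\PP}\|f-g\|^2_{L^2(\omega_T)}\lesssim\lambda^{-2}\osc(\TT)^2 .
\]
Consequently, the attempt with budget $B$ would produce at most
\[
 \#\TT_0+2^d\,\#\{K:\ o_K>\vartheta\eps/\sqrt B\}\le C\lambda^dN+C\,C_{\rm tol}^2\,(\lambda\vartheta)^{-2}B
\]
cells. Fix $\lambda$ such that the last term is at most $B/2$. Then the attempt is completed as soon as $B\ge2C\lambda^dN$.

\step2 There are at most $B$ leaves of $\DD$, so the sum of their $o_K^2$ is at most $(\vartheta\eps)^2$. By bounded overlap, the descendants $K'$ of a cell $K$ that lie $l$ levels below $K$ satisfy $\sum_{K'}o_{K'}^2\lesssim4^{-l}o_K^2$. Since $\PP\subseteq W_j$, the Friedrichs inequality gives $\beta_K(F)\lesssim o_K$ for all cells. This proves the first estimate in~\eqref{eq:data}.

Each $T\in\TT_\eps$ lies in a leaf $K$ of $\DD$. All cells that form $\omega_K$ were generated when $o_K$ was computed. Hence every element of $\TT_\eps$ that touches $T$ lies in one of them, i.e., $\omega_T\subseteq\omega_K$. Bounded overlap of the patches $\omega_T$ proves the second estimate.
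\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:conv}]
\step1 Fix $J$ such that $C_{\rm loc}2^{-J/2}\le1/2$ and $q_{\rm ctr}:=q_0+\nu\widetilde LC_{\rm loc}2^{-J/2}<1$. Let $R_0:=F-\AA v_0$. Since $\beta_K(\AA v_0)=0$ for all $K$, Proposition~\ref{prop:loc} and~\eqref{eq:data} give
\[
 \|\Phi^*R_0\|_2\le\zeta+\tfrac12\|\Phi^*R_0\|_2+C\vartheta\eps .
\]
For small $\vartheta$, this implies $\enorm{u^\star-v_0}\le\|\Phi^*R_0\|_2/\widetilde\alpha\le2\zeta/\widetilde\alpha+\eps\le2^{k_0}\eps$.

\step2 Suppose that stage $\delta$ starts with $\enorm{u^\star-\Phi c}\le\delta$. Consider one relaxation, with $v=\Phi c$ and $R:=F-\AA v$. By the choice of $\DD_\delta$, \eqref{eq:data}, Lemma~\ref{lem:local}, and $\eps\le\delta$,
\[
 \sum_{K\notin\KK}\beta_K(R)^2\lesssim\sum_{K\notin\DD_\delta}\beta_K(F)^2+\sum_{K\notin\UU(c,\delta)}U_K(c)^2\lesssim(\vartheta\delta)^2 .
\]
The new iterate $v^+$ differs from the full Zarantonello step by the terms with $\mu\notin\Lambda(\KK)$. Thus~\eqref{eq:zar}, Proposition~\ref{prop:loc}, and $\|\Phi^*R\|_2\le\widetilde L\enorm{u^\star-v}$ yield
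\[
 \enorm{u^\star-v^+}\le q_{\rm ctr}\enorm{u^\star-v}+C\vartheta\delta .
\]
Hence all iterates of the stage have error $\lesssim\delta$. Given $\vartheta$, choose $M$ with $q_{\rm ctr}^M\le\vartheta$. After $M$ relaxations, the error is $\lesssim\vartheta\delta$.

\step3 Let $v=\Phi c$ be the input of Thin. If the entry $\mu=(j,z)$ is not computed, then any $K\in\TT^{j-1}$ containing $z$ lies outside $\UU^+(c,\delta)$. Therefore Lemma~\ref{lem:local} gives $\|a(v)-\widetilde a\|_2\lesssim\vartheta\delta$. With~\eqref{eq:frame} and Step~2, we obtain for small $\vartheta$ that
\begin{equation}\label{eq:atilde}
 \|a(u^\star)-\widetilde a\|_2\le C\vartheta\delta\le\delta/8 .
\end{equation}
The output $c^+$ of Thin thus satisfies $\enorm{u^\star-\Phi c^+}\le\|a(u^\star)-c^+\|_2\le\delta/2$.

\step4 By induction, $\|\nabla(u^\star-u_\eps)\|\le\enorm{u^\star-u_\eps}\le\eps/2$. For small $\vartheta$, \eqref{eq:data} gives $\osc(\TT_\eps)\le\eps/2$. Finally, all cells in the support of any $\varphi_\mu$ with $c_\mu\ne0$ have been generated, so $u_\eps\in\XX(\TT_\eps)$.
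\end{proof}

\section{Proof of Theorem~\ref{thm:sparse} (Bernstein inequality)}\label{sec:sparse}

Let $N:=\#\TT$ and $e:=\err(\TT,v)$. We consider the faces $E$ of $\TT$ that are shared by two elements $T_+$ and $T_-$ lying in the same element of $\TT_0$. Sums over $E$ run over these faces. Let $h_E:={\rm diam}(E)$, let $q_\pm\in\P_p$ coincide with $v$ on $T_\pm$, and set
\[
 \psi_E:=q_+-q_-\qquad\text{and}\qquad\eta_E:=\|\nabla\psi_E\|_{L^2(T_+)} .
\]
The PDE enters through the following lemma, which controls the jumps of \emph{all} derivatives of $v$ by the error.

\begin{lemma}\label{lem:jump}
It holds that $\sum_E\eta_E^2\lesssim e^2$, and hence $\sum_E\eta_E^\tau\lesssim(N^\sigma e)^\tau$.
\end{lemma}

\begin{proof}
Let $\omega_E:=T_+\cup T_-$, let $n$ be a unit normal of $E$, and let $g\in\PP$ be optimal for $\omega_{T_+}$ in~\eqref{eq:err}. On $\omega_E$, the function $g$ is a single polynomial and $A$ does not depend on $x$. For $w\in H^1_0(\omega_E)$,
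\[
 (g,w)-(\AA v)(w)=(g-f,w)+(\AA u^\star-\AA v)(w).
\]
Testing with bubble functions~\cite{verfuerth} gives
\[
 h_E\|g+\div A(\nabla q_\pm)\|_{L^2(T_\pm)}+h_E^{1/2}\|(A(\nabla q_+)-A(\nabla q_-))\cdot n\|_{L^2(E)}\lesssim e_E,
\]
where $e_E:=\|\nabla(u^\star-v)\|_{L^2(\omega_E)}+h_E\|f-g\|_{L^2(\omega_E)}$. Since $\sum_Ee_E^2\lesssim e^2$, it suffices to show $\eta_E\lesssim e_E$. Note that $\psi_E$ vanishes on $E$.

If $p=1$, then $\nabla\psi_E$ is a constant multiple of $n$. Thus (P2) gives $\alpha|\nabla\psi_E|\le|(A(\nabla q_+)-A(\nabla q_-))\cdot n|$, and the claim follows.

If $p\ge2$, then $A(\xi)=\mathbf A\xi$ on $\omega_E$ for a matrix $\mathbf A$. Norms of polynomials on $T_+$ and $T_-$ are equivalent, so subtracting the two volume terms yields
\begin{equation}\label{eq:cauchy}
 h_E\|\div\mathbf A\nabla\psi_E\|_{L^2(T_+)}+h_E^{1/2}\|\mathbf A\nabla\psi_E\cdot n\|_{L^2(E)}\lesssim e_E .
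\end{equation}
The left-hand side is a norm on $\{\psi\in\P_p:\psi|_E=0\}$. To see this, let $E\subset\{x_d=0\}$ and write $\psi=\sum_{k\ge k_1}x_d^k\,\chi_k(x_1,\dots,x_{d-1})$ with $k_1\ge1$ and $\chi_{k_1}\ne0$. If $k_1=1$, then $\mathbf A\nabla\psi\cdot n=\pm\mathbf A_{dd}\chi_1\neq0$ on $E$. If $k_1\ge2$, then the coefficient of $x_d^{k_1-2}$ in $\div\mathbf A\nabla\psi$ is $k_1(k_1-1)\mathbf A_{dd}\chi_{k_1}\ne0$. After scaling and a rigid motion, $T_+$ and $\mathbf A$ range over compact sets. Hence this norm is uniformly equivalent to $\|\nabla\psi\|_{L^2(T_+)}$, and~\eqref{eq:cauchy} gives $\eta_E\lesssim e_E$.

The second assertion follows from H\"older's inequality, since there are $\OO(N)$ faces.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:sparse}]
For almost every $x\in\Omega$, let $q_x\in\P_p$ be the polynomial that represents $v$ near $x$. For a cell $K\in\TT^j$, write $h:=2^{-j}$ and $[q]_K:=\|\nabla q\|_{L^2(K)}$, and define
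\[
 m_K:=\Big(\frac1{|K|^2}\int_K\int_K[q_x-q_y]_K^\tau\,{\rm d}x\,{\rm d}y\Big)^{1/\tau}.
\]

\step1 We bound $m_K$ by the jumps. The cell $K$ is convex and lies in an element of $\TT_0$. Thus, for almost all $x,y\in K$, the difference $q_x-q_y$ is the sum of $\pm\psi_E$ over the faces crossed by the segment $[x,y]$. If $E$ meets $K$, then
\[
 [\psi_E]_K\lesssim(h/h_E)^{d/2}(1+h/h_E)^{p-1}\eta_E,
\]
because $\nabla\psi_E$ has degree $p-1$.

Let $x,y$ be independent and uniformly distributed in $K$, and let $h_E\le h$. Then the segment crosses $E$ with probability $\lesssim(h_E/h)^{d-1}$. Indeed, if $x$ has distance $D$ from a fixed point of $E$, then the relevant points $y$ lie in a cone that occupies a fraction $\lesssim\min\{1,h_E/D\}^{d-1}$ of $K$, and the mean of $D^{1-d}$ over $K$ is $\lesssim h^{1-d}$.

Since $d\ge2$, we have $\tau(d/2+p-1)\le d/4$ and $d-1-d/4\ge1/2$. The subadditivity of $t\mapsto t^\tau$ therefore gives
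\[
 m_K^\tau\lesssim\sum_{E\cap K\ne\emptyset,\ h_E\le h}\Big(\frac{h_E}h\Big)^{1/2}\eta_E^\tau
 +\sum_{E\cap K\ne\emptyset,\ h_E>h}\Big(\Big(\frac h{h_E}\Big)^{d/2}\eta_E\Big)^\tau .
\]
By shape regularity, the second sum has boundedly many terms. Denote the first sum by $(m_K')^\tau$. Then
\[
 m_K\lesssim m_K'+m_K''\qquad\text{with}\qquad m_K'':=\sum_{E\cap K\ne\emptyset,\ h_E>h}(h/h_E)^{d/2}\eta_E .
\]
A face $E$ meets $\OO(1+(h_E/h)^{d-1})$ cells of level $j$. Summation over the levels and Lemma~\ref{lem:jump} show that
\begin{equation}\label{eq:m}
 \sum_K(m_K')^\tau\lesssim\sum_E\eta_E^\tau\lesssim(N^\sigma e)^\tau,\qquad
 \sum_K(m_K'')^2\lesssim\sum_E\eta_E^2\sum_{j:\,2^{-j}<h_E}\frac{2^{-j}}{h_E}\lesssim e^2 .
\end{equation}

\step2 We bound $\gamma_K(v)$ by the numbers $m_{K'}$. For each cell $K$, choose $y\in K$ such that $q_K:=q_y$ satisfies $|K|^{-1}\int_K[q_x-q_K]_K^\tau\,{\rm d}x\le m_K^\tau$. If $K'$ has the parent $K''$, then averaging over $x\in K'$ gives
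\[
 [q_{K'}-q_{K''}]_{K'}^\tau\le m_{K'}^\tau+2^dm_{K''}^\tau .
\]
For almost every $x$, all sufficiently small cells $K'\ni x$ satisfy $q_{K'}=q_x$. Hence, almost everywhere in $K$, we have $\nabla(v-q_K)=\sum_{K'\subsetneq K}\mathbf 1_{K'}\nabla(q_{K'}-q_{K''})$, where $K''$ is the parent of $K'$. Taking $L^1$-norms, we obtain
\begin{equation}\label{eq:gamma}
 \gamma_K(v)\lesssim\sum_{K'\subseteq K}\Big(\frac{|K'|}{|K|}\Big)^{1/2}(m_{K'}'+m_{K'}'') .
\end{equation}

\step3 We split the right-hand side of~\eqref{eq:gamma}. As in Step~3 of the proof of Lemma~\ref{lem:local}, the contribution of $m'$ is a sequence in $K$ whose $\ell^\tau$-quasi-norm is $\lesssim\|m'\|_\tau\lesssim N^\sigma e$.

For the contribution of $m''$, fix a face $E$ that meets $K$ and let $\underline h:=\min\{h,h_E\}$. For $h'=2^{-j'}\le\underline h$, the face meets $\OO((\underline h/h')^{d-1})$ cells $K'\subseteq K$ of level $j'$. The total weight of $\eta_E$ is thus at most a constant times
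\[
 \sum_{h'\le\underline h}\Big(\frac{\underline h}{h'}\Big)^{d-1}\Big(\frac{h'}h\Big)^{d/2}\Big(\frac{h'}{h_E}\Big)^{d/2}\lesssim\frac{\underline h^d}{(h\,h_E)^{d/2}} .
\]
The contribution of $m''$ is therefore bounded by a constant times
\[
 m_K''+\sum_{E\cap K\ne\emptyset,\ h_E\le h}(h_E/h)^{d/2}\eta_E .
\]
As in~\eqref{eq:m}, the last sum defines a sequence in $K$ with $\ell^\tau$-quasi-norm $\lesssim N^\sigma e$. Altogether, $\gamma_K(v)\le\gamma_K'+\gamma_K''$ with $\|\gamma'\|_\tau\lesssim N^\sigma e$ and $\|\gamma''\|_2\lesssim e$.

\step4 We have $|a_\mu(u^\star)|\le|a_\mu(v)|+|a_\mu(u^\star-v)|$ and $\beta_K(F)\le\beta_K(\AA v)+\beta_K(\AA u^\star-\AA v)$. In both estimates, the first term is controlled by Lemma~\ref{lem:local} and Step~3. The second term has $\ell^2$-norm $\lesssim e$, by~\eqref{eq:frame} and by~\eqref{eq:bessel} with $m+i$ in place of $m$, respectively. A sequence that is dominated by a sum of two nonnegative sequences splits into two parts dominated by these. This proves the theorem.
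\end{proof}

\section{Proof of Theorem~\ref{thm:cost} (instance-optimal costs)}\label{sec:cost}

From now on, hidden constants may also depend on $J$, $M$, $\vartheta$, and $C_{\rm tol}$. Let $N:=N(C_{\rm tol}\eps)$ and
\[
 n(\delta):=1+N(\eps/\delta)^{1/\sigma},\qquad\size(c,\delta):=\#\,{\rm supp}\,c+(|c|_\tau/\delta)^{1/\sigma},
\]
where $N(\eps/\delta)^{1/\sigma}$ is the product of $N$ and $(\eps/\delta)^{1/\sigma}$. We apply Theorem~\ref{thm:sparse} to a mesh $\TT$ that realizes $N$. It gives splittings with $\|x'\|_\tau\lesssim N^\sigma\eps\le n(\delta)^\sigma\delta$ and $\|x''\|_2\lesssim\eps$.

We use two elementary facts. Outside its $n$ largest entries, a sequence $x$ has $\ell^2$-norm at most $n^{-\sigma}\|x\|_\tau$ (Stechkin). A sequence with $n$ nonzero entries satisfies $\|x\|_\tau\le n^\sigma\|x\|_2$ (H\"older).

\subsection{Size of the active sets}

\begin{lemma}\label{lem:size}
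It holds that $k_0\lesssim\log(2N)$ and $\#\DD_\delta\lesssim n(\delta)$. Every vector $c$ that occurs in stage $\delta$ satisfies $\size(c,\delta)\lesssim n(\delta)$.
\end{lemma}

\begin{proof}
\step1 Let $u_0^\star\in\XX^0$ be the Galerkin solution. The C\'ea lemma and Theorem~\ref{thm:sparse} give
\[
 \|\nabla(u^\star-u_0^\star)\|\lesssim\|\nabla(u^\star-Q_0u^\star)\|\le\|(a_\mu(u^\star))_{\mu\notin\Lambda_0}\|_2\lesssim N^\sigma\eps .
\]
If $p=1$, then $A(x,0)=0$, equivalence of norms on $\XX^0$, and $d\ge2$ yield
\[
 \|\nabla u_0^\star\|\lesssim\|f\|_{L^1(\Omega)}\le\sum_{T\in\TT}|T|^{1/2}\|f\|_{L^2(T)}\lesssim N^{1/2}\osc(\TT)\lesssim N^\sigma\eps .
\]
For all $p$, we conclude $\zeta\le\widetilde L\enorm{u^\star-v_0}\lesssim N^\sigma\eps$. This bounds $k_0$.

\step2 Fix $C_\star\simeq1$ such that both splittings satisfy $\|x''\|_2\le\vartheta\delta/8$ for all $\delta\ge C_\star\eps$. For such $\delta$, Stechkin's estimate provides $\OO(n(\delta))$ cells outside which $(\beta_K(F))_K$ has $\ell^2$-norm at most $\vartheta\delta$. By minimality, $\#\DD_\delta\lesssim n(\delta)$. For $\delta<C_\star\eps$, Lemma~\ref{lem:data} gives $\#\DD_\delta\le\#\DD\lesssim N\lesssim n(\delta)$.

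\step3 We show that the output $c^+$ of either module satisfies
\begin{equation}\label{eq:growth}
 \size(c^+,\delta)\lesssim\size(c,\delta)+n(\delta).
\end{equation}
In Relax, \eqref{eq:Ubounds} and Step~2 show that the update has $\OO(\size(c,\delta)+n(\delta))$ entries. Its $\ell^2$-norm is at most $\nu\widetilde L\enorm{u^\star-\Phi c}\lesssim\delta$, so H\"older's inequality gives~\eqref{eq:growth}. In Thin, Lemma~\ref{lem:local} shows that $\widetilde a$ has $\OO(1+\size(c,\delta))$ entries and that $|\widetilde a|_\tau\lesssim|c|_\tau$.

\step4 For $\delta\ge C_\star\eps$, the output of Thin even satisfies
\begin{equation}\label{eq:reset}
 \size(c^+,\delta)\lesssim n(\delta),
\end{equation}
with a constant that does not depend on the size of the input. To see this, consider the levels $j\ge1$ and the splitting $x'+x''$ of $a(u^\star)$. By~\eqref{eq:atilde}, we have $\|\widetilde a-x'\|_2\le\delta/4$. Stechkin's estimate gives a set of $\OO(n(\delta))$ indices outside which $x'$ has $\ell^2$-norm at most $\delta/8$. Outside this set, $\widetilde a$ has norm at most $3\delta/8$. Hence Thin keeps $\OO(n(\delta))$ entries. On these entries, H\"older's inequality gives $|c^+|_\tau\lesssim\|x'\|_\tau+n(\delta)^\sigma\|\widetilde a-x'\|_2\lesssim n(\delta)^\sigma\delta$.

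\step5 The initial vector has size $\OO(1)$, and halving $\delta$ changes $\size(c,\delta)$ and $n(\delta)$ by bounded factors. Each stage calls $M+1$ modules. Each stage with $\delta\ge C_\star\eps$ ends with~\eqref{eq:reset}, and there are only $\OO(1)$ stages with $\delta<C_\star\eps$. Hence~\eqref{eq:growth} proves the last assertion.
\end{proof}

\subsection{Implementation}

The ancestors of the active cells may be far more numerous than the active cells themselves, so we must not visit all of them. A \emph{move} is the passage from a generated cell to its parent, to its children, or to the cells of the same level that touch it. It includes the generation of these cells if necessary. Let $S$ be the number of simplices generated during the whole run.

\begin{lemma}\label{lem:impl}
Algorithm~\ref{alg} can be implemented with the following properties.
\begin{itemize}
\item[\rm(i)] If $n_{\rm mov}$ moves are made in total, then $S\lesssim1+n_{\rm mov}$, and all moves together take $\OO(1+n_{\rm mov})$ operations.
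\item[\rm(ii)] Let $n:=1+\#\DD_\delta+\size(c,\delta)$. Then a call of Relax or Thin with input $c$ takes $\OO(n)$ moves and $\OO(n\log(2+S/n))$ further operations.
\end{itemize}
\end{lemma}

\begin{proof}
\step1 We realize the moves. The recursive routine of~\cite{dgs} computes $\refine$ by a sequence of edge bisections, each of which preserves conformity. Every invocation inspects one edge patch, which has bounded size, and then either bisects it or makes two recursive calls. Its costs are therefore proportional to the number of new simplices.

With each simplex, we store its parent and its children in the bisection forest, and the elements that touched it when it was created. These elements are bounded in number and comparable to it in size. If a cell $K'$ of the same level touches $K$, then $K'$ overlaps one of the elements stored with $K$. It is thus an ancestor or a descendant of that element, within boundedly many generations. Consequently, a move takes $\OO(1)$ operations and $\OO(1)$ calls of $\refine$ with one marked element. Now (R3) proves~(i).

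\step2 Let $\ZZ\supseteq\TT_0$ be a set of $\OO(n)$ generated simplices. Its \emph{compressed forest} consists of $\ZZ$ and the lowest common ancestors of pairs from $\ZZ$, each linked to its nearest proper ancestor in this set. We show how to build it in $\OO(n\log(2+S/n))$ operations.

For each element of $\TT_0$, list its generated descendants, including itself, in symmetric order: first subtree, root, second subtree. The lowest common ancestor of two entries is the unique entry of least generation in the closed interval between them. Store the list in the leaves of a balanced $(2,4)$-tree, and let each inner node point to the entry of least generation below it. Bisecting $T$ inserts its two children next to $T$. This leaves the pointers valid, except at nodes that are split, where they are recomputed in constant time. As there are no deletions, the total number of splits is $\OO(S)$. These costs are covered by~(i).

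Given $\ZZ$, flag the paths from its entries to the roots of the balanced trees, stopping at nodes that are already flagged. There are at most $S2^{-l}$ nodes of height $l$. So the number of flagged nodes is $\lesssim\sum_l\min\{n,\lfloor S2^{-l}\rfloor\}\lesssim n\log(2+S/n)$. A traversal of these nodes sorts $\ZZ$ and finds the entry of least generation between any two consecutive members. Adding these entries gives a sorted list of $\OO(n)$ simplices that is closed under lowest common ancestors. The compressed forest is its Cartesian tree with respect to the generation, and one pass with a stack builds it.

\step3 We compute $\UU(c,\delta)$. Let $\ZZ$ consist of $\TT_0$ and the cells with $b_K(c)\ne0$. One upward sweep through the compressed forest gives $\Gamma(T):=\sum_{K'\subseteq T}|K'|^{1/2}b_{K'}(c)$ for all its nodes $T$. This determines $U_K(c)$ for the cells $K$ that are nodes. If a cell $K$ lies strictly between a node $T$ and its parent in the compressed forest, then $U_K(c)=|K|^{-1/2}\Gamma(T)$, which decreases as we go up. For all other cells, $U_K(c)=0$.

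It therefore suffices to climb from each node until the threshold $t$ is missed or the next node is reached. By~\eqref{eq:Ubounds}, this takes $\OO(n)$ steps. Then $\UU^+(c,\delta)$, $\Lambda(\KK)$, and all cells needed for the active functions and for $\widetilde a$ are reached by $\OO(n)$ moves. Coefficients are stored with the cells, and duplicates are removed by flags.

\step4 We compute the integrals. Add the cells from Step~3 to $\ZZ$ and rebuild the compressed forest. We can write $v=\Phi c=\sum_{K\in\ZZ}\mathbf 1_KP_K$ with known polynomials $P_K$. A downward sweep gives, for each node $T$, the sum $\widehat P_T$ of the $P_K$ over all $K\supseteq T$. On the part of $T$ outside its compressed children $T'$, we have $v=\widehat P_T$. Hence, for $g$ in a fixed basis of $\P_{p-1}^d$,
\[
 \int_TA(\nabla v)\cdot g=\int_TA(\nabla\widehat P_T)\cdot g+\sum_{T'}\Big(\int_{T'}A(\nabla v)\cdot g-\int_{T'}A(\nabla\widehat P_T)\cdot g\Big).
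\]
By (P1) and (P3), $A(\nabla\widehat P_T)$ is a polynomial. So one upward sweep gives all these integrals exactly in $\OO(n)$ operations. The moments $\int_Tvq$ with $q\in\P_p$ are obtained in the same way. Each required value $(F-\AA v)(\varphi_\mu)$ or $a_\mu(v)$ now takes $\OO(1)$ operations.

Finally, the selection in Thin is D\"orfler marking with minimal cardinality, which has linear costs~\cite{pp}. This proves~(ii).
\end{proof}

\subsection{Conclusion of the proof}

In Algorithm~\ref{alg}(i), the attempt with budget $B$ takes $\OO(B)$ moves and operations, and each $\beta_K(F)$ takes $\OO(1)$. By Lemma~\ref{lem:data} and the geometric series, this part takes $\OO(N)$ moves and operations. The same holds for part~(ii), since $v_0$ is polynomial on every cell and $k_0\lesssim\log(2N)$.

Let $n_k:=n(2^k\eps)=1+2^{-k/\sigma}N$. Then $\sum_{k=0}^{k_0}n_k\lesssim N$. In part~(iii), we select $\DD_\eps$ from $\DD$ and then each $\DD_{2\delta}$ from $\DD_\delta$, keeping track of the discarded sum. By~\cite{pp} and Lemma~\ref{lem:size}, this takes $\OO(N+\sum_kn_k)=\OO(N)$ operations.

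By Lemmas~\ref{lem:size} and~\ref{lem:impl}(ii), stage $2^k\eps$ takes $\OO(n_k)$ moves. Altogether, $n_{\rm mov}\lesssim N$, and Lemma~\ref{lem:impl}(i) gives $S\lesssim N$. The function $x\mapsto x\log(2+S/x)$ is increasing and subadditive. Hence the remaining operations of all stages are bounded by a constant times
\[
 \sum_{k=0}^{k_0}n_k\log\Big(2+\frac S{n_k}\Big)\lesssim(k_0+1)\log(2+S)+N\sum_{k\ge0}(1+k)\,2^{-k/\sigma}\lesssim N .
\]
A last downward sweep through the whole forest writes down $\TT_\eps$ and the nodal values of $u_\eps$ in $\OO(S)$ operations. Thus $\#\TT_\eps\le\cost(\eps)\lesssim N=N(C_{\rm tol}\eps)$.\qed

\section{Proof of Proposition~\ref{prop:lower} (costs of the standard loop)}\label{sec:lower}

Fix a smooth function $\widehat u\ne0$ that is compactly supported in the interior of the reference simplex and orthogonal to $\P_{p-2}$. Let $K\in\TT^n$. Let $u^\star$ be the affine transplant of $\widehat u$ to $K$, extended by zero and normalized by $\|\nabla u^\star\|=1$. Let $f:=-\Delta u^\star$. By (R1), $\|D^2u^\star\|\lesssim2^n$ and ${\rm dist}({\rm supp}\,u^\star,\partial K)\gtrsim2^{-n}$.

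\step1 For $l\in\N$, we generate $K$ and all its descendants of level $n+l$ by marking at most $nd+2^{ld}$ elements. By (R3), the resulting mesh $\TT$ has $\OO(n+2^{ld})$ elements. If $l$ exceeds a constant, then only patches of elements inside $K$ meet ${\rm supp}\,u^\star$. A Scott--Zhang interpolant $v$ of $u^\star$ then satisfies $\err(\TT,v)\lesssim2^{-n-l}\|D^2u^\star\|\lesssim2^{-l}$. A fixed $l$, independent of $n$, gives $N(1/2)\lesssim n$.

\step2 By induction, $\TT^\ell$ is a refinement of $\TT_\ell$. Indeed, $\TT^{\ell+1}$ is then a conforming refinement of $\TT_\ell$ in which every element is bisected, and $\TT_{\ell+1}$ is the coarsest one in which those of $\MM_\ell$ are.

For $\ell\le n$, every $v\in\XX(\TT_\ell)$ is therefore a polynomial on $K$. Hence $(\nabla u^\star,\nabla v)=-\int_Ku^\star\Delta v=0$, and $\|\nabla(u^\star-v)\|\ge1$. An error of at most $1/2$ thus requires $\ell>n$. Each step adds at least one element, so $\sum_{\ell'\le\ell}\#\TT_{\ell'}\ge\sum_{\ell'=0}^n(\ell'+1)\ge n^2/2$.\qed

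\begin{thebibliography}{99}\small
\bibitem{beev} M.~Bachmayr, M.~Eigel, H.~Eisenmann, I.~Voulis, A convergent adaptive finite element stochastic Galerkin method based on multilevel expansions of random fields, arXiv:2403.13770.
\bibitem{bdd} P.~Binev, W.~Dahmen, R.~DeVore, Adaptive finite element methods with convergence rates, Numer. Math. 97 (2004).
\bibitem{bddp} P.~Binev, W.~Dahmen, R.~DeVore, P.~Petrushev, Approximation classes for adaptive methods, Serdica Math. J. 28 (2002).
\bibitem{by} F.~Bornemann, H.~Yserentant, A basic norm equivalence for the theory of multilevel methods, Numer. Math. 64 (1993).
\bibitem{bfmps} P.~Bringmann, M.~Feischl, A.~Mira\c ci, D.~Praetorius, J.~Streitberger, On full linear convergence and optimal complexity of adaptive FEM with inexact solver, arXiv:2311.15738.
\bibitem{axioms} C.~Carstensen, M.~Feischl, M.~Page, D.~Praetorius, Axioms of adaptivity, Comput. Math. Appl. 67 (2014).
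\bibitem{ckns} J.~M.~Casc\'on, C.~Kreuzer, R.~H.~Nochetto, K.~G.~Siebert, Quasi-optimal convergence rate for an adaptive finite element method, SIAM J. Numer. Anal. 46 (2008).
\bibitem{cdd02} A.~Cohen, W.~Dahmen, R.~DeVore, Adaptive wavelet methods II: beyond the elliptic case, Found. Comput. Math. 2 (2002).
\bibitem{cdd03} A.~Cohen, W.~Dahmen, R.~DeVore, Adaptive wavelet schemes for nonlinear variational problems, SIAM J. Numer. Anal. 41 (2003).
\bibitem{cdpx} A.~Cohen, R.~DeVore, P.~Petrushev, H.~Xu, Nonlinear approximation and the space $BV(\R^2)$, Amer. J. Math. 121 (1999).
\bibitem{dp} R.~DeVore, V.~Popov, Interpolation of Besov spaces, Trans. Amer. Math. Soc. 305 (1988).
\bibitem{dgs} L.~Diening, L.~Gehring, J.~Storn, Adaptive mesh refinement for arbitrary initial triangulations, Found. Comput. Math.; arXiv:2306.02674.
\bibitem{dks} L.~Diening, C.~Kreuzer, R.~Stevenson, Instance optimality of the adaptive maximum strategy, Found. Comput. Math. 16 (2016).
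\bibitem{ds} L.~Diening, J.~Storn, Optimal AFEM convergence for any bulk parameter smaller than one, arXiv:2610.39719.
\bibitem{ghps} G.~Gantner, A.~Haberl, D.~Praetorius, S.~Schimanko, Rate optimality of adaptive finite element methods with respect to overall computational costs, Math. Comp. 90 (2021).
\bibitem{hp} S.~Har-Peled, Geometric Approximation Algorithms, American Mathematical Society, 2011.
\bibitem{ip} M.~Innerberger, D.~Praetorius, Instance-optimal goal-oriented adaptivity, Comput. Methods Appl. Math. 21 (2021).
\bibitem{ks} C.~Kreuzer, M.~Schedensack, Instance optimal Crouzeix--Raviart adaptive finite element methods for the Poisson and Stokes problems, IMA J. Numer. Anal. 36 (2016).
\bibitem{kv} C.~Kreuzer, A.~Veeser, Oscillation in a posteriori error estimation, Numer. Math. 148 (2021).
\bibitem{li} Y.~Li, Rate optimality of AFEM with maximum marking, arXiv:2611.03387.
\bibitem{oswald} P.~Oswald, Multilevel Finite Element Approximation, Teubner, 1994.
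\bibitem{pp} C.-M.~Pfeiler, D.~Praetorius, D\"orfler marking with minimal cardinality is a linear complexity problem, Math. Comp. 89 (2020).
\bibitem{rs} N.~Rekatsinas, R.~Stevenson, An optimal adaptive wavelet method for first order system least squares, Numer. Math. 140 (2018).
\bibitem{ruede} U.~R\"ude, Fully adaptive multigrid methods, SIAM J. Numer. Anal. 30 (1993).
\bibitem{stevenson03} R.~Stevenson, Adaptive solution of operator equations using wavelet frames, SIAM J. Numer. Anal. 41 (2003).
\bibitem{stevenson07} R.~Stevenson, Optimality of a standard adaptive finite element method, Found. Comput. Math. 7 (2007).
\bibitem{veeser} A.~Veeser, Approximating gradients with continuous piecewise polynomial functions, Found. Comput. Math. 16 (2016).
\bibitem{verfuerth} R.~Verf\"urth, A Posteriori Error Estimation Techniques for Finite Element Methods, Oxford University Press, 2013.
\bibitem{zeidler} E.~Zeidler, Nonlinear Functional Analysis and its Applications II/B, Springer, 1990.
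\end{thebibliography}

\end{document}
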